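\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The ball multiplier with algebraic weights]
{A characterization of the algebraic weights for the ball multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ball multiplier in $\R^n$, and more generally the Fourier multiplier of a smooth convex body with positive curvature, is studied in weighted $L^2$ spaces. The weights $w$ under consideration include all those built from semialgebraic functions by sums, products and real powers; no symmetry is assumed. It is shown that the multiplier is bounded in $L^2(w)$ if and only if $w$ satisfies the Muckenhoupt $A_2$ condition on the boxes of size $R\times\sqrt R\times\dots\times\sqrt R$, $R\ge1$. In particular, for a polynomial $Q$ it is bounded in $L^2(|Q|^s)$ exactly when $|s|\deg Q<1$, which for $Q=|x|^2$ is Hirschman's theorem. As an application, every nonnegative differential operator with constant coefficients, multiplied by a sign that changes across a sphere, is similar to a selfadjoint operator.
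\end{abstract}

\maketitle

\section{Introduction}

We consider the Fourier multiplier
\[
Sf(x)=(2\pi)^{-n}\int_\Omega e^{ix\cdot\xi}\widehat f(\xi)\,d\xi,\qquad f\in L^2(\R^n),\quad n\ge2,
\]
where $\Omega$ is a bounded open convex set whose boundary is $C^\infty$ and has everywhere positive Gaussian curvature. The principal case is the ball. A \emph{weight} is a measurable function $w$ with $0<w<\infty$ a.e., and we write $w(F)=\int_Fw$. We say that $S$ is bounded in $L^2(w)$ if $\int|Sf|^2w\le C\int|f|^2w$ for all $f\in L^2(\R^n)$.

By Fefferman's theorem \cite{F71} the ball multiplier is unbounded in $L^p$ for $p\ne2$, and it is an old problem to determine the weights for which it is bounded in $L^2(w)$. Hirschman \cite{H61} proved boundedness for $w=|x|^\alpha$, $|\alpha|<1$. Stein \cite{S79} proposed that such inequalities should be governed by averages of the weight over eccentric rectangles. For radial weights, where spherical harmonics and Bessel functions are available, there is a detailed theory, see \cite{A81,CRS92,DMOS08,M90}. Much less is known without symmetry. The related conjectures of Stein and Mizohata--Takeuchi for the Fourier extension operator hold with a power loss \cite{CIW24} and are false for general weights \cite{C25,C26}. On the other hand, Hao, Wang and Zhang \cite{HWZ26} recently proved the Mizohata--Takeuchi conjecture in the plane for indicator functions of semialgebraic sets of bounded complexity.

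The aim of this paper is to solve the weight problem for $S$, in all dimensions, for a class of weights that we call \emph{algebraic}. This class contains all semialgebraic weights, for instance moduli of rational functions and distances to real algebraic varieties, and it is closed under sums, products and real powers. A \emph{tube} is a rectangular box with half side lengths $R,\sqrt R,\dots,\sqrt R$, $R\ge1$, in any position and direction. Theorem~\ref{main} states that for an algebraic weight $w$ the operator $S$ is bounded in $L^2(w)$ if and only if
\begin{equation}\label{A2}
[w]:=\sup_{T\text{ tube}}\frac{w(T)}{|T|}\,\frac{w^{-1}(T)}{|T|}<\infty .
\end{equation}
The norm is controlled by $[w]$ and the complexity of $w$. In particular, for every real polynomial $Q\ne0$,
\[
S\text{ is bounded in }L^2(|Q|^s)\quad\text{if and only if}\quad |s|\deg Q<1,
\]
with a bound independent of the coefficients of $Q$. Condition \eqref{A2} is necessary for every weight. Whether it is sufficient for weights that are not algebraic is not decided here.

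The proof is an induction on scales for sums of wave packets. Its geometric core is a variant of Guth's transverse equidistribution \cite{G18}, and the definiteness of the second fundamental form plays the same role as in \cite{GHI19}. Since $S$ contains all scales with equal strength, the usual losses $R^\varepsilon$, or even $\log R$, cannot be afforded. We avoid them by adapting the length of each induction step to the shape of a polynomial on the tube in question.

Section~2 introduces algebraic weights and contains the facts on polynomials that we need. Section~3 is devoted to sums of wave packets; the essential point is the contraction estimate in Proposition~\ref{step}. The characterization is proved in Section~4. In Section~5 we treat powers of polynomials, the distance to a cone, and the similarity problem for a class of indefinite partial differential operators.

\section{Preliminaries on tubes, polynomials and algebraic weights}

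For a unit vector $\omega$ let $\xi(\omega)$ be the point of $\partial\Omega$ with outer normal $\omega$. The assumptions on $\Omega$ give
\begin{equation}\label{gauss}
|\xi(\omega)-\xi(\omega')|\asymp|\omega-\omega'|,\qquad
\omega\cdot\bigl(\xi(\omega)-\xi(\omega')\bigr)\asymp|\omega-\omega'|^2 .
\end{equation}
Put $I=[-1,1]^n$. A tube of \emph{scale} $R$ and \emph{direction} $\omega_T$ is written as
\[
T=x_T+A_TI,\qquad A_T=O_T\diag(R,\sqrt R,\dots,\sqrt R),
\]
where $O_T$ is orthogonal and $O_Te_1=\omega_T$. We set $kT=x_T+kA_TI$. If $T$ and $T'$ have scales $R$ and $R'=\tau R\le R$, then inspection of the columns shows that
\begin{equation}\label{geom}
\|A_T^{-1}A_{T'}\|\lesssim\Lambda\sqrt\tau,\qquad
\|A_{T'}^{-1}A_T\|\lesssim\Lambda/\tau,\qquad
\Lambda:=1+\sqrt{R'}\,|\omega_T-\omega_{T'}| .
\end{equation}

Let $Q$ be a nonconstant real polynomial of degree at most $m$. For a compact convex set $X$ put $\osc_XQ=\max_XQ-\min_XQ$. We call $X$ \emph{regular} if $0<\max_X|Q|\le2\min_X|Q|$, and \emph{singular} otherwise. Note that
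\begin{equation}\label{sing}
\max\nolimits_X|Q|\le2\osc_XQ\qquad\text{if $X$ is singular.}
\end{equation}
A weight $w$ is called \emph{algebraic} if the following condition holds for some $Q$ and some constant $K$:
\begin{itemize}
\item[(I)] $w(y)\le Kw(z)$ whenever the segment $[y,z]$ is regular.
\end{itemize}

\begin{lemma}\label{class}
Sums, products and real powers of algebraic weights are algebraic. Every semialgebraic weight is algebraic.
\end{lemma}

\begin{proof}
Let $Q=Q_1Q_2$. By compactness, $\max|Q_1|\max|Q_2|\le C_m\max|Q|$ on every segment. Hence $\max|Q_1|\le2C_m\min|Q_1|$ on a segment which is regular for $Q$. By Markov's inequality such a segment splits into boundedly many segments which are regular for $Q_1$. Thus (I) persists, with a controlled constant, when the polynomial is replaced by a multiple. This gives the first assertion.

If $w$ is semialgebraic, there are polynomials $a_k$, not all zero, with $\sum_ka_kw^k=0$, and a nonconstant polynomial $a$ such that $w$ is continuous and positive where $a\ne0$, see \cite[Chapter~2]{BCR98}. Let $Q$ be the product of $a$ and the nonzero $a_k$. On a regular segment each nonzero $|a_k|$ is comparable to a constant. At each point of the segment the two largest terms of $\sum a_kw^k$ have comparable moduli, so $w\asymp|a_k/a_l|^{1/(l-k)}$ for some $k\ne l$. The continuous function $\log w$ therefore takes its values in boundedly many intervals of bounded length, and (I) follows.
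\end{proof}

We shall also use a condition of $A_\infty$ type:
\begin{itemize}
\item[(II)] $w(T)\le Kw(F)<\infty$ for every tube $T$ and every measurable $F\subset T$ with $|F|\ge|T|/2$.
\end{itemize}
It follows from \eqref{A2} with $K=4[w]$, since $|F|^2\le w(F)\,w^{-1}(T)$. Applying (II) to a chain of concentric tubes we obtain
\begin{equation}\label{doubling}
w(kT)\lesssim k^Cw(T),\qquad k\ge1 .
\end{equation}
Here and in Section~3 all constants depend only on $\Omega$, $m$ and $K$, unless stated otherwise.

The equivalence of norms on the polynomials of degree at most $m$ gives
\begin{equation}\label{osc}
\osc_{kT}Q\lesssim k^m\osc_TQ,\qquad
\osc_{T'}Q\lesssim\max\{\theta,\theta^m\}\osc_TQ,
\end{equation}
where $k\ge1$, $T\cap T'\ne\emptyset$ and $\theta=\|A_T^{-1}A_{T'}\|$. The Remez inequality of Brudnyi and Ganzburg \cite{BG73} gives
\begin{equation}\label{remez}
\bigl|\{y\in T:|Q(y)|\le\delta\max\nolimits_T|Q|\}\bigr|\lesssim\delta^{1/m}|T|,\qquad\delta>0 .
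\end{equation}
Since $\osc_TQ\le2\max_T|Q|$, the same holds with $\osc_TQ$ in place of the maximum. The usual stopping time argument yields a weighted version.

\begin{lemma}\label{sublevel}
Assume that condition {\rm(II)} holds. There is $\gamma\in(0,1)$ such that for every tube $T$ of scale $R$ and every $\delta\ge R^{-1/2}$
\[
w\bigl(\{y\in T:|Q(y)|\le\delta\osc_TQ\}\bigr)\lesssim\delta^\gamma w(T).
\]
\end{lemma}

\begin{proof}
By \eqref{doubling} we may enlarge $T$ so that $R$ is a power of $4$. Divide $T$ into $2^{n+1}$ parallel tubes of scale $R/4$ and continue down to scale $1$; call all these tubes cells. Let $F$ be the union of the cells of scale $1$ which meet the set in question. By \eqref{osc} we have $|Q|\lesssim\delta\osc_TQ$ on $F$, so $|F|\lesssim\delta^{1/m}|T|$.

Let $F_j$ be the union of the cells in which $F$ has density greater than $2^{-j(n+2)}$. Then $F\subset F_1\subset F_2\subset\cdots$. Suppose that $|F|\le2^{-(j+1)(n+2)}|T|$, and let $P$ be maximal among the cells defining $F_{j+1}$. Comparison with its parent shows that $F$ has density at most $\frac122^{-j(n+2)}$ in $P$. Hence $|F_j\cap P|\le|P|/2$, and (II) gives $w(F_j)\le(1-K^{-1})w(F_{j+1})$. The assertion follows by iteration.
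\end{proof}

The next lemma will restrict the directions of tubes on which $Q$ has a given oscillation. It is an elementary instance of the Kostant--Rosenlicht principle that orbits of unipotent groups are closed. For a real polynomial $q(t,u)$, $t\in\R$, $u\in\R^{n-1}$, let
\[
N(q)=\{v\in\R^{n-1}:v\cdot\nabla_uq\equiv0\}.
\]

\begin{lemma}\label{shear}
For every $q$ and $C_0>0$ there is $L(q)\ge1$ with the following property. If $|z_0|\le C_0$ and the function $(t,u)\mapsto q(z_0+(t,u+tv))$ has oscillation at most $C_0$ on $I$, then $\dist(v,N(q))\le L(q)$.
\end{lemma}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $q$ and $C_0$. The operators $(ta+b)\cdot\nabla_u$, $a,b\in\R^{n-1}$, commute and form a finite dimensional space $\mathfrak g$. Let $z_0=(t_0,u_0)$ and $X=(t-t_0)v\cdot\nabla_u\in\mathfrak g$. The polynomial $e^Xq=q(t,u+(t-t_0)v)$ is bounded on $z_0+I$, so it has bounded coefficients.

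Write $q=\sum_dq_d$ with $q_d$ homogeneous of degree $d$ in $u$. We show by downward induction that $Xq_d$ is bounded. Suppose that this holds for all indices $j>d$. The linear map $Y\mapsto(Yq_j)_{j>d}$ on $\mathfrak g$ has a linear right inverse on its range. Hence there is a bounded $Y\in\mathfrak g$ with $Yq_j=Xq_j$ for $j>d$. By commutativity, $X^kq_j=Y^kq_j$ for these $j$ and all $k$. The part of $e^Xq$ of degree $d-1$ in $u$ is therefore
\[
q_{d-1}+Xq_d+\sum_{k\ge2}\frac1{k!}Y^kq_{d-1+k},
\]
and so $Xq_d$ is bounded. It follows that $(t-t_0)v\cdot\nabla_uq$ is bounded. Hence so is $v\cdot\nabla_uq$, which is a linear function of $v$ with kernel $N(q)$.
\end{proof}

\section{Sums of wave packets}

Throughout this section $w$ satisfies conditions (I) and (II). For $R\in\{1,4,4^2,\dots\}$ let $\Theta_R$ be a maximal $R^{-1/2}$-separated set of unit vectors. For each $\omega\in\Theta_R$ fix the matrix $A_{R,\omega}$ of a tube of scale $R$ and direction $\omega$. Let $\TT$ be the family of the tubes $A_{R,\omega}(k+I)$, $k\in\Z^n$, indexed by $(R,\omega,k)$. For $T\in\TT$ and a function $a$ on $\R^n$ put
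\[
\psi_T[a](y)=e^{i\xi(\omega_T)\cdot y}\,a\bigl(A_T^{-1}(y-x_T)\bigr),\qquad
\kappa(T)=\frac{\max_T|Q|}{\osc_TQ}\ge\frac12 .
\]
An \emph{amplitude} is a smooth function supported in $I$, and $\|a\|$ is its norm in the Sobolev space $H^{10n}$. For a finite family $\cF\subset\TT$ with amplitudes $a_T$ we write
\[
\Psi(\cF)=\sum_{T\in\cF}\psi_T[a_T],\qquad \cE(\cF)=\sum_{T\in\cF}w(T)\|a_T\|^2 .
\]
The \emph{level} of $T$ is the number $\lambda\in2^\Z$ with $\lambda\le\osc_TQ<2\lambda$. We also fix an amplitude $\chi$ with $\sum_{k\in\Z^n}\chi(\cdot-k)=1$.

Our goal is to bound $\Psi(\cF)$ in $L^2(w)$. For regular tubes this is a matter of unweighted orthogonality.

\begin{proposition}\label{regular}
If all $T\in\cF$ are regular and satisfy $\kappa(T)\le\kappa$, then
\[
\int|\Psi(\cF)|^2w\lesssim\log(2+\kappa)\,\cE(\cF).
\]
\end{proposition}

\begin{proof}
Sort the tubes by their level and by the dyadic size of $w(T)/|T|$. For $y\in T$ we have $w(y)\asymp w(T)/|T|$ and $|Q(y)|/\kappa\le\osc_TQ\le4|Q(y)|$. Thus only $O(\log(2+\kappa))$ classes contribute at any point, and it suffices to prove
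\begin{equation}\label{bessel}
\int|\Psi(\cF)|^2\lesssim\sum_{T\in\cF}|T|\,\|a_T\|^2
\end{equation}
for tubes of one level.

Let $T,T'$ be two such tubes which intersect, and use the notation of \eqref{geom}. Since their oscillations are comparable, \eqref{geom} and \eqref{osc} force $\tau^{-1}\lesssim\Lambda^2$. In particular both norms in \eqref{geom} are $O(\Lambda^3)$. If one of the two tubes is given and $\Lambda\le2^j$, $j\ge1$, then the other has $O(j)$ possible scales, $O(2^{2j(n-1)})$ directions for each scale, and $O(2^{3jn})$ positions for each direction. On the other hand, integration by parts in the direction of $\xi(\omega_T)-\xi(\omega_{T'})$ and \eqref{gauss} give
\[
\bigl|(\psi_T[a_T],\psi_{T'}[a_{T'}])\bigr|\lesssim\Lambda^{-10n}|T|^{1/2}|T'|^{1/2}\|a_T\|\,\|a_{T'}\| .
\]
Now \eqref{bessel} follows from Schur's test.
\end{proof}

Packets on singular tubes will be cut into shorter packets. The reduction of the scale depends on the normalized polynomial
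\[
q_T(z)=\frac{Q(x_T+A_Tz)-Q(x_T)}{\osc_TQ}.
\]
From now on $\tau$ denotes a negative power of $4$. We call $T$ \emph{$\tau$-admissible} if there is a real polynomial $q$ of degree at most $m$ such that
\begin{equation}\label{adm}
\max\nolimits_I|q_T-q|<\tau^{m+1}\qquad\text{and}\qquad L(q)^n\le\tau^{-\gamma/4}.
\end{equation}
Here $\gamma$ is taken from Lemma~\ref{sublevel}. The number $L(q)$ is taken from Lemma~\ref{shear}, with a constant $C_0=C_0(n,m)$ which is fixed in Step~3 below.

\begin{proposition}\label{step}
Let $\tau$ be sufficiently small, and let $\cF$ consist of singular $\tau$-admissible tubes of scales at least $\tau^{-2}$. Then $\Psi(\cF)=\Psi(\cF')$ for a finite family $\cF'\subset\TT$ with suitable amplitudes, whose scales are $\tau$ times scales of $\cF$. Moreover, $\kappa(T')\lesssim\tau^{-m}$ for $T'\in\cF'$, and
\[
\cE(\cF')\lesssim\tau^{-n}\cE(\cF),\qquad
\cE(\cF'_{\rm sing})\lesssim\tau^{\gamma/8}\cE(\cF),
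\]
where $\cF'_{\rm sing}$ consists of the singular tubes in $\cF'$. The constants do not depend on $\tau$.
\end{proposition}

\begin{proof}
\emph{Step 1: The new packets.} Put $R'=\tau R$ and assign to each $\omega\in\Theta_R$ a parent $\omega'\in\Theta_{R'}$ with $|\omega-\omega'|\le R'^{-1/2}$. Different pairs $(R,\omega')$ will produce different members of $\TT$. We may therefore assume that all tubes of $\cF$ have the same scale $R$ and the same parent $\omega'$.

Let $A'=A_{R',\omega'}$, and let $\cF'$ consist of the tubes $T'=A'(k+I)$ which meet a tube of $\cF$. Define the amplitudes $a_{T'}$ by
\[
\psi_{T'}[a_{T'}](y)=\chi(A'^{-1}y-k)\,\Psi(\cF)(y).
\]
Then $\Psi(\cF')=\Psi(\cF)$. If $T'$ meets $T\in\cF$, then \eqref{geom} holds with $\Lambda\le2$. Hence $T'\subset CT$ and, by \eqref{osc},
\begin{equation}\label{levels}
\tau^m\osc_TQ\lesssim\osc_{T'}Q\lesssim\sqrt\tau\,\osc_TQ .
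\end{equation}
As $T$ is singular, this gives $\kappa(T')\lesssim\tau^{-m}$.

We have $\|A_T^{-1}A'\|\lesssim\sqrt\tau$, and $|A'^t(\xi(\omega_T)-\xi(\omega'))|\lesssim1$ by \eqref{gauss}. Leibniz' rule therefore yields
\begin{equation}\label{leibniz}
\|a_{T'}\|^2\lesssim\sum_{|\alpha|\le10n}\frac1{|T'|}\int_{T'}\Bigl|\sum_{T\in\cF}\psi_T[b_{T,\alpha}]\Bigr|^2,
\qquad b_{T,\alpha}=\sum_{|\beta|\le|\alpha|}c_{T\alpha\beta}\,\partial^\beta a_T .
\end{equation}
The numbers $c_{T\alpha\beta}$ do not depend on $T'$ and satisfy $|c_{T\alpha\beta}|\lesssim\tau^{|\beta|/2}$.

Each $T'$ meets $O(\tau^{-(n-1)/2})$ tubes $T\in\cF$. For these tubes \eqref{doubling} gives $w(T')/|T'|\lesssim\tau^{-(n+1)/2}w(T)/|T|$. By the Cauchy--Schwarz inequality, arbitrary amplitudes $b_T$ satisfy
\begin{equation}\label{crude}
\sum_{T'\in\cF'}\frac{w(T')}{|T'|}\int_{T'}\Bigl|\sum_{T\in\cF}\psi_T[b_T]\Bigr|^2
\lesssim\tau^{-n}\sum_{T\in\cF}w(T)\|b_T\|_{L^2}^2 .
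\end{equation}
This proves the bound for $\cE(\cF')$. It also shows that the terms with $|\beta|>n$ in \eqref{leibniz} contribute only $O(\tau\cE(\cF))$.

Fix $\alpha$ and let $b_T$ be the sum of the remaining terms of $b_{T,\alpha}$. Sobolev's embedding gives $\|b_T\|_{C^n}\lesssim\|a_T\|$. Let $\cG$ be the set of tubes in $\cF$ of a given level $\lambda$, and put
\[
G=\sum_{T\in\cG}\psi_T[b_T],\qquad W=\sum_{T'}\frac{w(T')}{|T'|}\one_{T'},
\]
where $T'$ runs over the tubes of $\cF'_{\rm sing}$ which meet a tube of $\cG$. By \eqref{levels} each $T'$ meets tubes of only $O(\log\tau^{-1})$ levels. It therefore remains to prove
\begin{equation}\label{goal}
\int W|G|^2\lesssim\tau^{\gamma/4}\cE(\cG).
\end{equation}

Cover $\R^n$ by balls $B$ of radius $\sqrt R$ whose doubles have bounded overlap, and let $\cG_B$ be the set of tubes in $\cG$ which meet $B$. Fix $B$ with $\cG_B\ne\emptyset$. Choose $T_0\in\cG_B$, with data $x_0,A_0,O_0,\omega_0$, and let $q$ be a polynomial as in \eqref{adm} for $T_0$. Put
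\[
L=L(q),\qquad E=O_0\bigl(\{0\}\times N(q)\bigr),\qquad d=\dim E .
\]
We shall see that $W$ is controlled by averages along $E$, and that the packets of $\cG_B$ are almost orthogonal along $E$. If $d=0$, integration over $E$ means evaluation.

\emph{Step 2: The weight along $E$.} With a large constant $C_1$ define
\[
Z=\{|Q|\le C_1\sqrt\tau\lambda\},\qquad V(y)=|A'I|^{-1}\,w\bigl(Z\cap(y+2A'I)\bigr).
\]
Neither depends on $B$. We claim that
\begin{equation}\label{WV}
W(y)\lesssim V(y+e)\qquad\text{for }y\in B,\ e\in E,\ |e|\le\sqrt R .
\end{equation}
Let $T'\ni y$ be one of the at most $3^n$ tubes contributing to $W(y)$. Both $T'$ and $T'+e$ lie in $CT_0$, and $q$ is constant in the direction $A_0^{-1}e$. Hence \eqref{adm} gives
\[
|Q(z+se)-Q(z)|\lesssim\tau^{m+1}\lambda,\qquad z\in T',\quad0\le s\le1 .
\]
By \eqref{remez} and \eqref{levels} there is $F\subset T'$ with $|F|\ge|T'|/2$ on which $|Q|\gtrsim\tau^m\lambda$. For small $\tau$ the segments $[z,z+e]$, $z\in F$, are thus regular. Conditions (II) and (I) now give
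\[
w(T')\lesssim w(F)\lesssim w(F+e).
\]
Since $T'$ is singular, \eqref{sing} and \eqref{levels} show that $F+e\subset Z$. Also $F+e\subset y+e+2A'I$, and \eqref{WV} follows.

\emph{Step 3: The directions of the tubes.} Let $T\in\cG_B$. We have
\[
|\omega_T-\omega_0|\le2(\tau R)^{-1/2}\le2\sqrt\tau,
\]
so there is $v\in\R^{n-1}$ with $|v|\lesssim\tau^{-1/2}$ such that $A_0(1,v)=R\,\omega_T/(\omega_T\cdot\omega_0)$. Write the centre of $B$ as $x_0+A_0z_0$, where $|z_0|\lesssim1$. The points
\[
x_0+A_0\bigl(z_0+(t,u+tv)\bigr),\qquad(t,u)\in I,
\]
lie in $CT$, and $T$ has the same level as $T_0$. Hence $q_{T_0}(z_0+(t,u+tv))$ has oscillation $O(1)$ on $I$. By \eqref{adm}, replacing $q_{T_0}$ by $q$ changes this function by $O(\tau^{m+1}\tau^{-m/2})$. Thus the hypotheses of Lemma~\ref{shear} hold with some $C_0=C_0(n,m)$, and $\dist(v,N(q))\le L$. Now
\[
\omega_T-\omega_0=(\omega_T\cdot\omega_0)R^{-1/2}O_0(0,v)+(\omega_T\cdot\omega_0-1)\omega_0 .
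\]
The last term is $O((\tau R)^{-1})$, and this is $O(R^{-1/2})$ because $R\ge\tau^{-2}$. Consequently
\[
\dist(\omega_T-\omega_0,E)\lesssim LR^{-1/2}.
\]

For $T,U\in\cG_B$ let $\Delta\omega=\omega_T-\omega_U$ and $\Delta\xi=\xi(\omega_T)-\xi(\omega_U)$, and let $\pi_E$ be the orthogonal projection onto $E$. From \eqref{gauss} we obtain
\[
|\Delta\omega|^2\lesssim\Delta\xi\cdot\Delta\omega\lesssim|\pi_E\Delta\xi|\,|\Delta\omega|+LR^{-1/2}|\Delta\omega|,
\]
and therefore
\begin{equation}\label{sep}
1+\sqrt R\,|\Delta\omega|\lesssim L\bigl(1+\sqrt R\,|\pi_E\Delta\xi|\bigr).
\end{equation}

\emph{Step 4: Orthogonality along $E$.} Let $\Pi$ be a translate of $E$ which meets $B$. Majorize $\one_{\Pi\cap B}$ by a smooth bump function on $\Pi$ of width $O(\sqrt R)$. Expanding the square and integrating by parts $n$ times we find
\[
\int_{\Pi\cap B}|G|^2\lesssim R^{d/2}\sum_{T,U\in\cG_B}
\frac{\|a_T\|\,\|a_U\|}{(1+\sqrt R\,|\pi_E\Delta\xi|)^n}
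\lesssim L^nR^{d/2}\sum_{T\in\cG_B}\|a_T\|^2 .
\]
The second inequality follows from \eqref{sep} and Schur's test. Indeed, the directions are $R^{-1/2}$-separated on a sphere of dimension $n-1$, and each occurs $O(1)$ times in $\cG_B$.

Averaging \eqref{WV} over $e$ gives $\sup_{\Pi\cap B}W\lesssim R^{-d/2}\int_{\Pi\cap2B}V$. We multiply the two estimates and integrate over $\Pi$:
\[
\int_BW|G|^2\lesssim\tau^{-\gamma/4}\sum_{T\in\cG_B}\|a_T\|^2\int_{2B}V .
\]
Finally, for each $T\in\cG$,
\[
\sum_{B:\,B\cap T\ne\emptyset}\int_{2B}V\lesssim w(Z\cap CT)\lesssim\tau^{\gamma/2}w(T).
\]
Here we used \eqref{doubling} and Lemma~\ref{sublevel}, with $\delta=C_1\sqrt\tau$, for the concentric tube of scale $C^2R$. Summation over $B$ gives \eqref{goal}.
\end{proof}

A compactness argument shows that finitely many values of $\tau$ suffice. This closes the induction.

\begin{proposition}\label{packets}
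For every finite family $\cF\subset\TT$ with amplitudes $a_T$,
\[
\int|\Psi(\cF)|^2w\lesssim\sum_{T\in\cF}\kappa(T)\,w(T)\|a_T\|^2 .
\]
\end{proposition}

\begin{proof}
The regular tubes are handled by sorting them according to the dyadic size of $\kappa(T)$ and using Proposition~\ref{regular} and the triangle inequality.

Let $N_j$ be the least constant such that $\|\Psi(\cF)\|_{L^2(w)}\le N_j\cE(\cF)^{1/2}$ for all families of singular tubes of scales at most $4^j$. The overlap of such tubes is bounded in terms of $j$, and $\sup|a|\lesssim\|a\|$. Hence $N_j\le C(n,j)<\infty$. We have to bound $N_j$ independently of $j$.

Choose $\tau_0$ so small that Proposition~\ref{step} applies for $\tau\le\tau_0$ and that, with the constant $C$ of that proposition,
\[
\sum_{\tau\le\tau_0}(C\tau^{\gamma/8})^{1/2}\le\tfrac12 .
\]
All $q_T$ belong to the compact set of real polynomials $q$ of degree at most $m$ with $q(0)=0$ and $\osc_Iq=1$. For each such $q$ choose $\tau(q)\le\tau_0$ with $L(q)^n\le\tau(q)^{-\gamma/4}$. Finitely many of the open balls in $C(I)$ with centre $q$ and radius $\tau(q)^{m+1}$ cover this set. Thus there is $\tau_1>0$, depending only on $\Omega$, $m$ and $K$, such that every tube is $\tau$-admissible for some $\tau\in[\tau_1,\tau_0]$.

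Given a family $\cF$ as above, estimate the tubes of scale less than $\tau_1^{-2}$ by bounded overlap. Split the others into disjoint families $\cF_\tau$ of $\tau$-admissible tubes, $\tau_1\le\tau\le\tau_0$, and apply Proposition~\ref{step} to each of them. By Proposition~\ref{regular} the resulting regular tubes contribute at most $C'\cE(\cF)^{1/2}$ to the norm, where $C'$ depends on $\tau_1$ but not on $j$. The resulting singular tubes contribute at most
\[
\sum_\tau N_j\bigl(C\tau^{\gamma/8}\cE(\cF_\tau)\bigr)^{1/2}\le\tfrac12N_j\cE(\cF)^{1/2}.
\]
Hence $N_j\le C''+\frac12N_j$, and $N_j\le2C''$ for all $j$.
\end{proof}

\section{Weighted estimates for the multiplier}

We can now characterize the algebraic weights for $S$.

\begin{theorem}\label{main}
Assume that the weight $w$ satisfies condition {\rm(I)}. Then $S$ is bounded in $L^2(w)$ if and only if the tube condition \eqref{A2} holds. In this case the norm of $S$ is bounded in terms of $\Omega$, $\deg Q$, $K$ and $[w]$.
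\end{theorem}

In particular the answer is the same for all bodies $\Omega$ under consideration. Since $\deg Q$ and $K$ are unchanged by dilations, rescaling gives the corresponding result for partial Fourier integrals.

\begin{corollary}
Let $w$ be an algebraic weight. The multipliers $\one_{t\Omega}$, $t>0$, are uniformly bounded in $L^2(w)$ if and only if $w(P)\,w^{-1}(P)\le C|P|^2$ for all rectangular boxes $P$ of size $a\times b\times\dots\times b$, $a\ge b>0$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Sufficiency.} We use the standard decomposition of the multiplier, cf.\ \cite{F73}:
\[
\one_\Omega=\sum_{R}\sum_{\omega\in\Theta_R}\mu_{R,\omega}^2 .
\]
The functions $\mu_{R,\omega}$ are real, their supports have bounded overlap, and the functions $\eta\mapsto\mu_{R,\omega}(\xi(\omega)+(A_{R,\omega}^t)^{-1}\eta)$ form a bounded set in $C_c^\infty(\R^n)$. To obtain them, write points near $\partial\Omega$ as $\xi(\nu)-r\nu$ and take quadratic partitions of unity adapted to $r\asymp R^{-1}$ and $|\nu-\omega|\le2R^{-1/2}$. The interior part is assigned to $R=1$.

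The kernel of $\mu_{R,\omega}$ has the form
\[
k_{R,\omega}(y)=|\det A_{R,\omega}|^{-1}e^{i\xi(\omega)\cdot y}\,\Phi_{R,\omega}(A_{R,\omega}^{-1}y),
\]
where the $\Phi_{R,\omega}$ lie in a bounded set of Schwartz functions. The multiplier $\mu_{R,\omega}^2$ maps $f$ to $\int(f,k_{R,\omega}(\cdot-x))\,k_{R,\omega}(\cdot-x)\,dx$. For $T\in\TT$ of scale $R$ and direction $\omega$, and for $\theta\in[0,1]^n$, put $\varphi_T=\psi_T[\Phi_{R,\omega}(\cdot-\theta)]$. The substitution $x=x_T+A_T\theta$ gives
\begin{equation}\label{repr}
(Sf,g)=2^n\int_{[0,1]^n}\sum_{T\in\TT}\frac{(f,\varphi_T)(\varphi_T,g)}{|T|}\,d\theta,\qquad f,g\in L^2(\R^n).
\end{equation}

We claim that every weight with (I) and (II) satisfies
\begin{equation}\label{synth}
\int\Bigl|\sum_Tc_T\varphi_T\Bigr|^2w\lesssim\sum_Tw(T)|c_T|^2
\end{equation}
for all finite sums, uniformly in $\theta$. For $w=1$ this follows from the bounded overlap of the Fourier supports and the decay of $\Phi_{R,\omega}$.

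In general, let $l\in\Z^n$, $\langle l\rangle=1+|l|_\infty$ and $T_l=T+A_Tl\in\TT$, so that $T_l\subset\langle l\rangle T\subset2\langle l\rangle T_l$. Write $\varphi_T=\sum_l\varphi_{T,l}$, where
\[
\varphi_{T,l}(y)=\chi\bigl(A_T^{-1}(y-x_T)-l\bigr)\varphi_T(y).
\]
Then $\varphi_{T,l}=\psi_{T_l}[a_{T,l}]$ with $\|a_{T,l}\|\le C_N\langle l\rangle^{-N}$ for every $N$. Let $\varphi_T^0$ be the sum of the terms for which $\langle l\rangle T$ is regular, and let $\varphi_T^1$ be the sum of the others.

If $\langle l\rangle T$ is singular, then $\kappa(T_l)\lesssim\langle l\rangle^m$ by \eqref{sing} and \eqref{osc}. Moreover, $w(T_l)\lesssim\langle l\rangle^Cw(T)$. We apply Proposition~\ref{packets} for each fixed $l$ and sum over $l$. This gives \eqref{synth} with $\varphi_T^1$ in place of $\varphi_T$. Taking $w=1$ and subtracting, we also obtain
\begin{equation}\label{near}
\int\Bigl|\sum_Tc_T\varphi^0_T\Bigr|^2\lesssim\sum_T|T|\,|c_T|^2 .
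\end{equation}
By (I) we have $w\asymp w(T)/|T|$ wherever $\varphi_T^0\ne0$. If the tubes are sorted by the dyadic size of $w(T)/|T|$, then only $O(1)$ classes contribute at any point. Applying \eqref{near} to each class gives \eqref{synth} for the $\varphi_T^0$, and the claim is proved.

Under \eqref{A2} both $w$ and $w^{-1}$ satisfy (I) and (II). The dual forms of \eqref{synth} for these two weights are
\[
\sum_T\frac{|(g,\varphi_T)|^2}{w(T)}\lesssim\int|g|^2w^{-1},\qquad
\sum_T\frac{|(f,\varphi_T)|^2}{w^{-1}(T)}\lesssim\int|f|^2w .
\]
Since $|T|^{-2}\le[w]/(w(T)w^{-1}(T))$, formula \eqref{repr} and the Cauchy--Schwarz inequality yield $|(Sf,g)|\lesssim\|f\|_{L^2(w)}\|g\|_{L^2(w^{-1})}$, as required.

\emph{Necessity.} This is a test of Knapp type, and condition (I) is not used. Let $S$ be bounded in $L^2(w)$. Its kernel $k$ is smooth and does not vanish near $0$. Hence every $\rho\in C_c^\infty$ supported close to $0$ has the form $\rho=ku$ with $u\in C_c^\infty$. The identity
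\[
\rho*f(x)=(2\pi)^{-n}\int\widehat u(\eta)\,e^{i\eta\cdot x}\,S(e^{-i\eta\cdot}f)(x)\,d\eta
\]
shows that convolution with $\rho$ is bounded in $L^2(w)$. The same applies to the derivatives of $\rho$. Fix $\rho$ such that $\widehat\rho\ne0$ on $\overline\Omega$, and put
\[
h_\omega(\xi)=\omega\cdot\bigl(\xi-\xi(-\omega)\bigr)\,\widehat\rho(\xi).
\]
The multipliers $h_\omega\one_\Omega$ are then bounded in $L^2(w)$, uniformly in $\omega$. Furthermore, $h_\omega(\xi(-\omega))=0$ and $|h_\omega(\xi(\omega))|\gtrsim1$. By the divergence theorem and stationary phase (see \cite[\S7.7]{Ho90}) their kernels satisfy
\[
k_\omega(x)=|x|^{-\frac{n+1}2}\sum_\pm c_\pm(\nu)\,h_\omega(\xi(\pm\nu))\,e^{ix\cdot\xi(\pm\nu)}+O\bigl(|x|^{-\frac{n+3}2}\bigr),\qquad\nu=\frac x{|x|},
\]
with continuous nonvanishing functions $c_\pm$.

Let $T$ be a tube of scale $R$ and direction $\omega$, and let $T_1=T+HR\omega$ with $H$ large. For $x\in T_1-T$ we have $|\nu-\omega|\lesssim H^{-1}R^{-1/2}$. By \eqref{gauss} this gives $|x\cdot(\xi(\nu)-\xi(\omega))|\lesssim H^{-1}$. Therefore
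\[
(HR)^{\frac{n+1}2}e^{-ix\cdot\xi(\omega)}k_\omega(x)\longrightarrow c_+(\omega)\,h_\omega(\xi(\omega))\qquad(H\to\infty),
\]
uniformly in $T$ and $x$. Fix a large $H$ and let $f(y)=e^{i\xi(\omega)\cdot y}\min\{w(y)^{-1},j\}\one_T(y)$. Then $|k_\omega*f|\gtrsim|T|^{-1}\int|f|$ on $T_1$, while $\int|f|^2w\le\int|f|$. Letting $j\to\infty$ we obtain
\[
w(T_1)\,w^{-1}(T)\lesssim|T|^2 .
\]
The same argument for $T_1$ and $-\omega$ gives $w(T)\,w^{-1}(T_1)\lesssim|T|^2$. We multiply these inequalities and use $w(T_1)\,w^{-1}(T_1)\ge|T|^2$. This proves \eqref{A2}.
\end{proof}

\section{Examples}

We first evaluate the tube condition for two families of non-radial weights. The first family is then applied to differential operators with an indefinite weight.

\subsection{Powers of polynomials}
Ricci and Stein \cite{RS87} observed that small powers of polynomials are Muckenhoupt weights, with constants depending only on the degree and the exponent. For $S$ we have the following statement.

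\begin{corollary}\label{poly}
Let $P$ and $Q$ be nonzero real polynomials.
\begin{itemize}
\item[(i)] If $s,t\ge0$, $s\deg P<1$ and $t\deg Q<1$, then $S$ is bounded in $L^2(|P|^s|Q|^{-t})$, with a bound independent of the coefficients of $P$ and $Q$.
\item[(ii)] For $s\in\R$, the operator $S$ is bounded in $L^2(|Q|^s)$ if and only if $|s|\deg Q<1$.
\end{itemize}
\end{corollary}

\begin{proof}
By the proof of Lemma~\ref{class}, the weight $w=|P|^s|Q|^{-t}$ satisfies (I) with constants depending only on the degrees and the exponents. From \eqref{remez} we get
\[
w(T)/|T|\lesssim(\max\nolimits_T|P|)^s(\max\nolimits_T|Q|)^{-t},
\]
and the reciprocal bound holds for $w^{-1}$. This proves (i) and the sufficiency in (ii).

Now let $m=\deg Q$ and $|s|m\ge1$. Take tubes centred at $0$ in a fixed direction in which the leading part of $Q$ does not vanish. Then $R^{-m}Q(A_Tz)\to cz_1^m$ with $c\ne0$ as $R\to\infty$. Since $|z_1|^{-|s|m}$ is not integrable on $I$, Fatou's lemma shows that \eqref{A2} fails.
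\end{proof}

\subsection{The distance to a cone}
Let $n\ge3$, $\Gamma=\{(x',x_n):|x'|=|x_n|\}$ and $w=\dist(\cdot,\Gamma)^\alpha$. Then $S$ is bounded in $L^2(w)$ if and only if $|\alpha|<\frac12$.

Indeed, $\dist(x,\Gamma)\asymp\bigl||x'|^2-x_n^2\bigr|/|x|$, so sufficiency follows from Corollary~\ref{poly}~(i). For necessity take the tubes with centre $R(e_1+e_n)$ and direction $e_2$. Then $R^{-1}\dist(x_T+A_Tz,\Gamma)$ tends to $\dist(e_1+e_n+z_1e_2,\Gamma)\asymp z_1^2$, and Fatou's lemma applies as before.

\subsection{Indefinite partial differential operators}
Let $p\ge0$ be a nonzero polynomial, let $\cA=p(-i\nabla)$ be the corresponding selfadjoint operator in $L^2(\R^n)$, and let $J$ be the multiplication by $2\one_\Omega-1$. For a half-space in place of $\Omega$, \'Curgus and Najman \cite{CN98} found a class of polynomials for which $J\cA$ is similar to a selfadjoint operator; elliptic problems were studied in \cite{CN94}. For the curved interface $\partial\Omega$ no further condition on $p$ is needed.

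\begin{corollary}
The operator $J\cA$ is similar to a selfadjoint operator in $L^2(\R^n)$.
\end{corollary}

\begin{proof}
Let $E$ be the spectral measure of $\cA$, and choose $s>0$ with $2s\deg p<1$. By Corollary~\ref{poly} for the body $-\Omega$ and the Fourier transform, $\|\cA^sJf\|\lesssim\|\cA^sf\|$, where $\|\cdot\|$ now denotes the norm of $L^2(\R^n)$. Hence
\begin{equation}\label{off}
\|E(\mu,\infty)\,J\,E[0,\nu]\|\lesssim(\nu/\mu)^s,\qquad\mu,\nu>0 .
\end{equation}
The passage from such a bound to similarity is essentially known, see \cite{AMN97,Cu85,V72}. We include the argument.

Let $t\in\R\setminus\{0\}$, $u\in\dom\cA$ and $g=(\cA-itJ)u$. Then $(\cA u,u)=\operatorname{Re}(g,u)\le\|g\|\|u\|$. Put $v=E[0,|t|]\,J\,E[0,\eta|t|]u$. For a small constant $\eta>0$, \eqref{off} gives
\[
\tfrac12|t|\,\|u\|^2-\eta^{-1}(\cA u,u)\le|t(Ju,v)|\le\|g\|\|u\|+|t|^{1/2}(\cA u,u)^{1/2}\|u\| .
\]
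Thus $|t|\|u\|\lesssim\|g\|$, and the same holds for the adjoint $\cA+itJ$. Consequently $R_t=(J\cA-it)^{-1}=(\cA-itJ)^{-1}J$ exists, and the operators $tR_t$ and $G_t=|t|^{1/2}\cA^{1/2}R_t$ are uniformly bounded.

Let $f\in\ran E(\lambda,2\lambda]$. If $\lambda\le|t|$, the identity $-itR_tf=f-R_tJ\cA f$ gives $\|G_tf\|\lesssim(\lambda/|t|)^{1/2}\|f\|$. If $\lambda>|t|$, put $\mu=(\lambda|t|)^{1/2}$ and write $Jf=h_1+h_2$ with $h_1=E[0,\mu]Jf$. Then $\|h_1\|\lesssim(\mu/\lambda)^s\|f\|$ by \eqref{off}. The function $u=(\cA-itJ)^{-1}h_2$ satisfies
\[
\|\cA^{1/2}u\|^2=\operatorname{Re}(h_2,u)\le\mu^{-1/2}\|f\|\,\|\cA^{1/2}u\| .
\]
In both cases $\|G_tf\|\lesssim\min\{\lambda/|t|,|t|/\lambda\}^\varepsilon\|f\|$ for some $\varepsilon>0$. As $\cA$ is injective, Schur's test over dyadic $\lambda$ shows that
\[
\langle f,g\rangle=\int_\R(\cA R_tf,R_tg)\,dt
\]
is a bounded nonnegative form on $L^2(\R^n)$.

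The operator $J\cA$ has dense domain and dense range. Hence $-itR_t$ tends strongly to the identity as $t\to\infty$ and to $0$ as $t\to0$. Its derivative is $-iJ\cA R_t^2$, and $R_t^*=JR_{-t}J$. It follows that
\[
(Jf,g)=-i\int_0^\infty(\cA R_tf,R_{-t}g)\,dt .
\]
The choice $g=Jf$ gives $\|f\|^2\lesssim\langle f,f\rangle^{1/2}\|f\|$, so $\langle\cdot,\cdot\rangle$ is an equivalent scalar product. Finally, for $f,g\in\dom\cA$,
\[
\langle J\cA f,g\rangle=\int_\R(J\cA R_tf,\cA R_tg)\,dt=\langle f,J\cA g\rangle .
\]
Since $\pm i$ belong to its resolvent set, $J\cA$ is selfadjoint in this scalar product.
\end{proof}

\end{document}
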